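\documentclass[oneside,reqno]{amsart}

\usepackage[totalheight=21 true cm, totalwidth=15 true cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\Mh}{\mathcal{M}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\U}{\operatorname{U}}
\newcommand{\PU}{\operatorname{PU}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\re}{\operatorname{Re}}

\title[Hyperbolic fundamental groups of projective surfaces]{On hyperbolic fundamental groups of projective surfaces and the failure of residual finiteness}
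\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Neither word hyperbolic groups nor fundamental groups of smooth projective varieties need be residually finite. We show that residual finiteness can fail for a group belonging to both classes.

More precisely, we construct an aspherical smooth complex projective surface with torsion-free word hyperbolic fundamental group, and on it a curve of genus six whose fundamental group injects but dies in every finite quotient. The surface is an abelian covering of a blown-up arithmetic ball quotient. The proof compares it with one of its Galois conjugates.
\end{abstract}

\maketitle

In \cite{Toledo}, Toledo answered a question of Serre by constructing smooth complex projective varieties whose fundamental groups are not residually finite. Further examples are due to Catanese, Koll\'ar and Nori (see \cite{CK}), and Hu and Wu \cite{HW} recently found projective surfaces with infinite fundamental group and no non-trivial finite \'etale covering. These constructions rest on theorems about central extensions of lattices of higher rank. In negative curvature the corresponding question goes back to Gromov \cite{Gromov}: is every word hyperbolic group residually finite? It was answered in the negative by OpenAI \cite{OpenAI}, and further counterexamples were given by Sandhu and Thom \cite{SaT} and by Lee and Miasnikov \cite{LM}. These groups do not come from complex geometry. K\"ahler groups obey strong restrictions, and the supply of hyperbolic ones is small. Apart from surface groups, the main sources are compact ball quotients, whose groups are linear, and the negatively curved branched coverings of Mostow and Siu \cite{MS} and of Stover and Toledo \cite{ST}. To our knowledge, the common special case of the two questions has remained open: \emph{is every word hyperbolic K\"ahler group residually finite?}

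We show that the answer is no, even for aspherical projective surfaces. In Theorem \ref{theo:main} we obtain a smooth complex projective surface $X$ with contractible universal covering and word hyperbolic fundamental group, together with a Fermat quintic curve $\Phi\subset X$, such that $\pi_1(\Phi)$ embeds into the intersection of all subgroups of finite index of $\pi_1(X)$. None of the counterexamples mentioned above is used.

As Serre observed \cite{Serre}, conjugation by an automorphism of $\C$ preserves finite \'etale coverings but may change the topological fundamental group. For Shimura varieties this was exploited by Milne and Suh \cite{MSuh}. We apply it to five totally geodesic curves on a ball quotient of deep level. In the universal covering they contain a small configuration of five lines with two triple points. Following Hirzebruch's construction for line arrangements \cite{Hirzebruch}, we blow up the triple points and take an abelian covering, which exists by a theorem of Stover and Toledo. The small configuration forces a Fermat curve over one triple point to have trivial image in the fundamental group. After conjugation a Gram determinant has the wrong sign, so the configuration cannot close up. The lines are then arranged like a forest, and a decomposition into free products shows that the fundamental group of the Fermat curve injects.

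The article is organized as follows. In section \ref{sec:1} we introduce the two conjugate ball quotients and determine the relative position of nearby lines. The use of congruences for this purpose is in the spirit of \cite{MR} and \cite{BHW}. In section \ref{sec:2} we construct the conjugate surfaces $X_1$ and $X_2$ and prove the vanishing statement on $X_1$. In section \ref{sec:3} we show that $X_2$ is aspherical and that its Fermat curves are $\pi_1$-injective. In section \ref{sec:4} we prove that $\pi_1(X_2)$ is hyperbolic, by means of Gromov's local-to-global principle, and deduce the main theorem.

\medskip

\noindent{\bf Conventions.} We write $\BB$ for the unit ball in $\C^2$ with the complex hyperbolic metric $d$ of sectional curvature in $[-4,-1]$, so that $d(0,z)=\operatorname{artanh}|z|$. A \emph{ball} $B(x,t)$ is an open metric ball of finite radius, and $[x,y]$ is the geodesic segment. A \emph{line} is a non-empty intersection of $\BB$ with a complex affine line. Lines and balls are convex, both for $d$ and in the Euclidean sense, and holomorphic isometries of $\BB$ permute them. A \emph{pencil} is a set of lines with a common point; it may be empty or consist of one line. A space is called \emph{aspherical} if each of its components is.

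\section{Mirrors in conjugate ball quotients}\label{sec:1}

In this section we define five curves on each of two conjugate ball quotients. Their intersections are the same on both surfaces, but their preimages in the ball look quite different (Proposition \ref{prop:sparse}).

\subsection{Two Shimura varieties}

Let $F=\QQ(\alpha)$ with $\alpha^2=2$, let $E=F(\sqrt{-1})$ and let $\oo$ be the ring of integers of $E$. Let $\tau_1,\tau_2$ be the real places of $F$, with $\tau_1(\alpha)=-\sqrt2$ and $\tau_2(\alpha)=\sqrt2$. Let $V_1=E^3$ be the hermitian space whose standard basis $e_1,e_2,e_3$ has the Gram matrix
\[
\begin{pmatrix}2&\alpha&\alpha\\ \alpha&2&\alpha\\ \alpha&\alpha&2\end{pmatrix}.
\]
The eigenvalues are $2-\alpha$, $2-\alpha$ and $2+2\alpha$. Hence $V_1$ has signature $(2,1)$ at $\tau_1$ and is positive definite at $\tau_2$. By the classification of hermitian spaces there is a space $V_2$ which is isometric to $V_1$ at all finite places, positive definite at $\tau_1$, and of signature $(2,1)$ at $\tau_2$. Both spaces are anisotropic. So a family of vectors in $V_j$ is linearly dependent if and only if its Gram determinant vanishes.

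Extend $\tau_j$ to $E$ and let $\BB_j\cong\BB$ be the set of negative one-dimensional subspaces of $V_j\otimes_{E,\tau_j}\C$. An isometry over the finite adeles identifies the finite adelic points of $\U(V_1)$ and $\U(V_2)$ with one group $G_f$. For compact open subgroups $K\subset G_f$ we have the complex projective Shimura varieties
\[
\Sh_j(K)=\U(V_j)(F)\backslash\,\BB_j\times G_f/K,\qquad j=1,2.
\]
The normalizer of $K$ acts on them by right translation.

\begin{theo}[Borovoi, Milne]\label{theo:conj}
For a suitable choice of the extensions of the $\tau_j$ and of the adelic isometry, there are $\sigma\in\Aut(\C)$ and isomorphisms $\Sh_1(K)^\sigma\cong\Sh_2(K)$, for all sufficiently small $K$, which commute with the action of the normalizer of $K$ in $G_f$.
\end{theo}

This is a case of Langlands' conjecture on conjugation of Shimura varieties, proved in \cite{Borovoi} and \cite{Milne83}; see \cite[II, Theorem 4.2]{Milne90}. For the formulation in terms of hermitian spaces see \cite{Gross} and \cite[Appendix C]{Liu}.

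Consider the following vectors of $V_1$, all of totally positive norm:
\[
v_1=e_1,\quad v_2=e_2,\quad v_3=e_3,\quad v_4=e_2-\alpha e_1,\quad v_5=e_2-e_3 .
\]
They are pairwise independent. The dependent triples are those with index sets $\{1,2,4\}$ and $\{2,3,5\}$, and we call these two sets \emph{special}. Let $r_i$ be the reflection of order two in $v_i$. For $i\le3$ we have $r_i(x)=x-\langle x,e_i\rangle e_i$. Moreover $r_4=r_1r_2r_1$, and $r_5$ interchanges $e_2$ and $e_3$ and fixes $e_1$. Thus all $r_i$ preserve $\oo^3$.

For a large integer $N$ let $K\subset G_f$ consist of the elements which preserve $\hat{\oo}^3$ and are congruent to $1$ modulo $N$. The $r_i$ normalize $K$ and are distinct modulo $K$. The components of $\Sh_j(K)$ are the quotients of $\BB_j$ by the groups $\Gamma_g=\U(V_j)(F)\cap gKg^{-1}$ with $g\in G_f$. An element of $\Gamma_g$ with a fixed point has finite order and is therefore trivial by Minkowski's lemma. So the components are smooth compact ball quotients.

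Let $M_1$ be the component of $\Sh_1(K)$ with $g=1$, and let $M_2=M_1^\sigma$, a component of $\Sh_2(K)$. On either surface, let $D_i$ be the union of the one-dimensional components of the fixed locus of $r_i$. By Theorem \ref{theo:conj}, conjugation by $\sigma$ carries $D_i\subset M_1$ to $D_i\subset M_2$.

Write $M_j=\Gamma_g\backslash\BB_j$. The point $[z,g]$ is fixed by $r_i$ if and only if $z$ is fixed by some
\begin{equation}\label{eq:type}
s\in\U(V_j)(F)\cap g\,r_iK\,g^{-1}.
\end{equation}
Then $s^2\in\Gamma_g$ fixes $z$, so $s^2=1$. Since $\tr s\equiv1$ modulo $N$, the element $s$ is the reflection in a vector $u\in V_j$. Its fixed set in $\BB_j$ is a line if $\tau_j\langle u,u\rangle>0$, and a point otherwise. In the first case we call the line a \emph{mirror of type $i$}. A mirror determines $s$ and hence its type. Distinct mirrors of the same type are disjoint, because $\Gamma_g$ acts freely. Thus $D_i$ is a smooth totally geodesic curve, possibly disconnected, whose preimage in $\BB_j$ is the union of the mirrors of type $i$. We write $\Mh_j$ for the locally finite set of all mirrors in $\BB_j$.

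\subsection{Nearby mirrors}

For non-zero vectors $u_1,\dots,u_m$ of $V_j$ put
\[
\gamma(u_1,\dots,u_m)=\frac{\det(\langle u_k,u_l\rangle)}{\prod_k\langle u_k,u_k\rangle}\in F .
\]
If $p_k$ is the orthogonal projection onto $Eu_k$, then
\begin{equation}\label{eq:gram}
\begin{aligned}
\gamma(u_1,u_2)&=1-\tr(p_1p_2),\\
\gamma(u_1,u_2,u_3)&=1-\sum_{k<l}\tr(p_kp_l)+\tr(p_1p_2p_3)+\tr(p_3p_2p_1).
\end{aligned}
\end{equation}

\begin{prop}\label{prop:sparse}
For every $R>0$ and all sufficiently large $N$ the following holds.
\begin{enumerate}[\upshape(i)]
\item For $j=1,2$, a ball of radius $R$ in $\BB_j$ meets at most one mirror of each type.
\item For $j=1,2$, at most three mirrors pass through a point of $\BB_j$. If there are three, their types form a special set.
\item The mirrors meeting a ball of radius $R$ in $\BB_2$ form a pencil.
\item Up to holomorphic isometry, the pencils of mirrors in $\BB_2$, labelled by their types, belong to a finite list which depends neither on $R$ nor on $N$.
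\end{enumerate}
\end{prop}

\begin{proof}
Consider $m\le3$ mirrors of types $i_1,\dots,i_m$ which meet a ball $B(x,R)\subset\BB_j$. Let $s_1,\dots,s_m$ be the reflections and $u_1,\dots,u_m$ their vectors. By \eqref{eq:type} we have
\[
\tr(s_1\cdots s_m)-\tr(r_{i_1}\cdots r_{i_m})\in N\oo .
\]
The product $s_1\cdots s_m$ moves $x$ by at most $6R$, so the absolute value of its trace at $\tau_j$ is bounded in terms of $R$. At the other infinite place it is at most $3$. There are only finitely many products $r_{i_1}\cdots r_{i_m}$. Hence for large $N$ the difference is zero. Since $p_k=(1-s_k)/2$, all traces in \eqref{eq:gram} agree with the corresponding traces for $v_{i_1},\dots,v_{i_m}$. In particular
\begin{equation}\label{eq:equal}
\gamma(u_1,\dots,u_m)=\gamma(v_{i_1},\dots,v_{i_m}).
\end{equation}

If $m=2$ and $i_1=i_2$, then \eqref{eq:equal} shows that $u_1$ and $u_2$ are proportional. This proves (i). The vectors of three mirrors through a point are dependent, so by (i) and \eqref{eq:equal} their types form a special set. No set of four indices has all its triples special, and (ii) follows.

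Now let $j=2$. As $V_1$ is positive definite at $\tau_2$, the right hand side of \eqref{eq:equal} is positive at $\tau_2$ whenever the $v_{i_k}$ are independent. For two distinct mirrors it follows that $u_1,u_2$ span a plane which is positive definite at $\tau_2$. Its orthogonal complement is a common point of the two mirrors in $\BB_2$. If the types of three distinct mirrors did not form a special set, all principal minors of the Gram matrix of $u_1,u_2,u_3$ would be positive at $\tau_2$. This is impossible, since $V_2$ has signature $(2,1)$ there. Hence $u_3$ lies in the span of $u_1,u_2$, and the third mirror passes through the intersection of the first two. This proves (iii).

Finally, the traces in \eqref{eq:gram} determine the Gram matrix of the unit normal vectors of a pencil, up to multiplication of these vectors by scalars of absolute value one. So they determine the pencil up to holomorphic isometry, which gives (iv).
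\end{proof}

From now on $R$ is a large real number and $N$ is chosen as in Proposition \ref{prop:sparse}. We will impose three lower bounds on $R$, one in each of the following sections. None of them depends on $N$.

By (iv) there is $0<\theta\le\pi/4$, independent of $R$ and $N$, such that non-zero tangent vectors to two distinct mirrors at a common point of $\BB_2$ make an angle of at least $\theta$. Comparison with the real hyperbolic plane gives $\kappa=\kappa(\theta)>0$ such that
\begin{equation}\label{eq:angle}
\angle_x(y,y')\ge\theta\quad\Longrightarrow\quad d(x,[y,y'])\le\kappa
\end{equation}
for all $x,y,y'\in\BB$. We regard the hypothesis as satisfied if $y=x$ or $y'=x$. Since closed balls are convex, we obtain for distinct $\ell,\ell'\in\Mh_2$ meeting in $x$, and for any $q\in\BB_2$:
\begin{equation}\label{eq:near}
d(q,\ell)\le t\ \text{ and }\ d(q,\ell')\le t\quad\Longrightarrow\quad d(q,x)\le t+\kappa .
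\end{equation}

\section{An abelian covering and its Fermat curves}\label{sec:2}

In this section we construct the surfaces $X_1$ and $X_2=X_1^\sigma$. We then find a curve on $X_1$ whose fundamental group has trivial image.

\subsection{The construction}

We need the following part of \cite[Theorem 1.2]{ST}.

\begin{theo}[Stover, Toledo]\label{theo:ST}
Let $\Gamma\backslash\BB$ be a smooth compact ball quotient, where $\Gamma\subset\PU(2,1)$ is a congruence lattice defined by a hermitian form over a CM field. Let $\varphi\in H^2(\Gamma,\ZZ)$ lie in the span of the Poincar\'e duals of totally geodesic divisors. Then for every $n\ge1$, the central extension of $\Gamma$ by $\ZZ/n$ with class $\varphi\bmod n$ is residually finite.
\end{theo}

A residually finite extension by $\ZZ/n$ splits over a subgroup of finite index. Hence there is a connected finite \'etale covering $M_1'\to M_1$ on which the preimages $D_i'$ of the five curves $D_i$ have trivial class in $H^2(M_1',\ZZ/5)$. The Gysin sequence
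\[
H^1(M_1'\smallsetminus D_i',\ZZ/5)\longrightarrow H^0(D_i',\ZZ/5)\longrightarrow H^2(M_1',\ZZ/5)
\]
provides a homomorphism $\chi_i\colon\pi_1(M_1'\smallsetminus D_i')\to\ZZ/5$ sending all meridians of $D_i'$ to $1$.

Let $A$ be the $\ZZ/5$-vector space with generators $w_1,\dots,w_5$ and relations
\[
w_1+w_2+w_4=0,\qquad w_2+w_3+w_5=0 .
\]
It has the basis $w_1,w_2,w_3$, and any two of the $w_i$ are independent. Put $D'=\bigcup_iD_i'$. The homomorphism
\[
\chi=\sum_i\chi_iw_i\colon\ \pi_1(M_1'\smallsetminus D')\longrightarrow A
\]
sends the meridians of $D_i'$ to $w_i$. It is surjective, because the fixed line of $r_i$ in $\BB_1$ is a mirror of type $i$ and so no $D'_i$ is empty.

Let $\tilde M_1$ be the blow-up of $M_1'$ in the triple points of $D'$, and let $\tilde D$ be the strict transform of $D'$. It is a divisor with normal crossings. A meridian of an exceptional curve is homologous to the sum of the meridians of the three branches. By Proposition \ref{prop:sparse} (ii) it is killed by $\chi$. Thus $\chi$ factors through the orbifold fundamental group
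\[
\Pi=\pi_1(\tilde M_1\smallsetminus\tilde D)\big/\langle\!\langle\,\mu^5 : \mu\text{ a meridian of }\tilde D\,\rangle\!\rangle .
\]
Let $X_1$ be the normalization of $\tilde M_1$ in the $A$-covering of $\tilde M_1\smallsetminus\tilde D$ defined by $\chi$. In local coordinates $X_1\to\tilde M_1$ has the form $(a,b)\mapsto(a^5,b)$ over a smooth point of $\tilde D$. Since the $w_i$ are pairwise independent, it has the form $(a,b)\mapsto(a^5,b^5)$ over a node. So $X_1$ is a smooth connected projective surface, and
\[
\pi_1(X_1)=\ker(\chi\colon\Pi\to A).
\]

An exceptional curve of $\tilde M_1$ meets $\tilde D$ in three points. Its orbifold fundamental group is the triangle group
\[
\Delta=\langle a,b,c\mid a^5=b^5=c^5=abc=1\rangle ,
\]
and $\chi$ embeds $\Delta^{\mathrm{ab}}\cong(\ZZ/5)^2$ into $A$. Hence every component $\Phi$ of the preimage of this curve in $X_1$ is isomorphic to the Fermat quintic, of genus six, and $\pi_1(\Phi)=[\Delta,\Delta]$. We call these components the \emph{Fermat curves} of $X_1$.

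Put $X_2=X_1^\sigma$. It arises in the same way from the finite \'etale covering $M_2'=(M_1')^\sigma$ of $M_2$ and the curves $D_i\subset M_2$. The local monodromies $w_i$ are multiplied by a common unit of $\ZZ/5$, given by the action of $\sigma$ on the fifth roots of unity. We absorb this unit by an automorphism of $A$.

\subsection{A relation in the fundamental group}

Let $\ell_i\in\Mh_1$ be the fixed line of $r_i$. The real points of $\BB_1$ form a hyperbolic plane, which meets each $\ell_i$ in a geodesic. The geodesics on $\ell_1,\ell_2,\ell_3$ bound a compact triangle $\Theta$ with angles $\pi/4$ and vertices
\[
P=\ell_1\cap\ell_2,\qquad Q=\ell_2\cap\ell_3,\qquad T=\ell_3\cap\ell_1 .
\]
The mirror $\ell_5$ meets $\Theta$ in the axis of symmetry joining $Q$ to the midpoint $S$ of the side $PT$. At $\tau_1$ we have $v_4=e_2+\sqrt2\,e_1$, a positive combination of $e_1$ and $e_2$, so $\ell_4$ meets $\Theta$ only in $P$. We take $R$ so large that $\Theta$ lies in a ball of radius $R$. By Proposition \ref{prop:sparse} (i), no other mirror meets this ball. Thus $P$ and $Q$ are triple points, while $S$ and $T$ are nodes.

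\begin{prop}\label{prop:trivial}
Let $\Phi_1\subset X_1$ be a Fermat curve over the image of $P$ in $M_1'$. Then the homomorphism $\pi_1(\Phi_1)\to\pi_1(X_1)$ is trivial.
\end{prop}

\begin{proof}
Push the interior of $\Theta$ slightly off $\ell_5$ along the open segment $QS$, in an imaginary direction and by an amount tending to zero at $Q$ and $S$. The result is an open disc in the complement of all mirrors, with the same boundary as $\Theta$. As it is simply connected, we can use it as a base point. For $x\in\{P,Q,S,T\}$, let $G_x\subset\Pi$ be the image of the fundamental group of a small ball around $x$ with the mirrors removed.

The open segments $PS$, $ST$, $PQ$, $QT$ and $QS$ determine meridians
\[
\mu_1,\quad\mu_1',\quad\mu_2,\quad\mu_3,\quad\mu_5
\]
respectively, where $QS$ is approached from the triangle $QST$. A meridian can be slid along its segment, so it lies in $G_x$ for both end points $x$.

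The local fundamental group at a node is abelian. At $S$ this gives $\mu_1'=\mu_1$ and $[\mu_1,\mu_5]=1$. At $T$ it gives $[\mu_1',\mu_3]=1$.

At a triple point, the homomorphism from the local fundamental group to $\Pi$ factors through the fundamental group of the exceptional curve with three points removed. The real sector between two adjacent mirrors projects to an arc in $\PP^1$ joining two of these points, and the loops around the two ends of this arc generate. So $G_Q$ is generated by $\mu_3$ and $\mu_5$, and $G_P$ is generated by $\mu_1$ and $\mu_2$.

It follows that $\mu_1$ centralizes $G_Q$. Since $\mu_2\in G_Q$, the group $G_P$ is abelian. But $G_P$ is the image in $\Pi$ of the triangle group $\Delta$ at $P$. Hence $\pi_1(\Phi_1)=[\Delta,\Delta]$ has trivial image in $\pi_1(X_1)\subset\Pi$.
\end{proof}

\section{The conjugate surface is aspherical}\label{sec:3}

In this section we show that nothing like Proposition \ref{prop:trivial} happens on $X_2$. From now on $\BB=\BB_2$, and mirrors are elements of $\Mh_2$.

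Let $\Lambda\subset\Mh_2$. The first homology of $\BB\smallsetminus\bigcup_{\ell\in\Lambda}\ell$ is free abelian on the meridians. Sending the meridian of a mirror of type $i$ to $w_i$ defines an $A$-covering. As in section \ref{sec:2} it extends to a branched covering of the blow-up of $\BB$ in the points lying on three members of $\Lambda$. We denote this complex manifold, which may be disconnected, by $W_\Lambda$. For $\Omega\subset\BB$ open, $W_\Lambda(\Omega)$ is the part over $\Omega$. If $\Omega$ is convex, it depends only on the members of $\Lambda$ which meet $\Omega$. The fibre of $W_\Lambda\to\BB$ over a triple point of $\Lambda$ is a disjoint union of Fermat curves, and all other fibres are finite. By construction,
\[
W_{\Mh_2}\cong X_2\times_{M_2'}\BB
\]
is an unramified covering of $X_2$.

\begin{lemma}\label{lemma:pencil}
Let $\Lambda$ be a pencil of mirrors through $x$, and let $\Omega\subset\BB$ be non-empty, open and convex in the Euclidean sense.
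\begin{enumerate}[\upshape(i)]
\item If $x\in\Omega$, then $W_\Lambda(\Omega)$ deformation retracts onto the fibre over $x$.
\item If $x\notin\Omega$, then $W_\Lambda(\Omega)$ is aspherical and contains no Fermat curve.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The homotheties with centre $x$ and ratio in $(0,1]$ preserve each member of $\Lambda$ and the complement of their union. They lift to $W_\Lambda(\Omega)$, and in the limit they give a retraction onto the fibre over $x$.

(ii) Projection from $x$ maps $\Omega$ onto a connected open set $U\subset\PP^1$. Some real hyperplane through $x$ misses $\Omega$. It contains a complex line through $x$, so $U\ne\PP^1$. The fibres of $\Omega\to U$ are convex, so a partition of unity gives a continuous section. The linear contraction of the fibres onto this section preserves the members of $\Lambda$ and their complement, and therefore lifts. Thus $W_\Lambda(\Omega)$ is homotopy equivalent to a finite branched covering of $U$, whose components are non-compact surfaces. The only possible triple point is $x$, which is not in $\Omega$.
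\end{proof}

The next lemma allows us to cut any finite set of mirrors into pencils. We assume from now on that $R>12\kappa+6$.

\begin{lemma}\label{lemma:cut}
Let $\Lambda$ be a finite set of mirrors which is not a pencil. After applying a holomorphic isometry of $\BB$, the hyperplane $\re z_1=0$ meets at most one member of $\Lambda$, and each of the open half-spaces it bounds contains a member of $\Lambda$.
\end{lemma}

\begin{proof}
Fix $o\in\BB$. Let $\ell\in\Lambda$ have maximal distance from $o$, and let $z\in\ell$ be the point nearest to $o$. By Proposition \ref{prop:sparse} (iii) we have $d(o,z)\ge R$. For $0<c<R$ let $p\in[o,z]$ be the point at distance $c$ from $z$. Choose coordinates with $p=0$ and $z=(\tanh c,0)$. Then $\ell$ is given by $z_1=\tanh c$, so it lies in the interior of
\[
H_c=\{y\in\BB:\re y_1\ge0\}.
\]
For $y\in H_c\smallsetminus\{p\}$ we have $\angle_p(o,y)\ge\pi/2$. We claim that
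\begin{equation}\label{eq:claim}
\text{every $m\in\Lambda$ which meets $H_c$ satisfies $d(z,m)\le2c+2\kappa$.}
\end{equation}
Choose $y\in m\cap H_c$, and choose $y'\in m$ with $d(o,y')\le d(o,z)$. One of the angles $\angle_p(y',y)$ and $\angle_p(o,y')$ is at least $\pi/4$. In the first case $d(p,m)\le\kappa$ by \eqref{eq:angle}, because $[y',y]\subset m$. In the second case \eqref{eq:angle} gives
\[
d(o,p)+d(p,y')\le d(o,y')+2\kappa\le d(o,p)+c+2\kappa ,
\]
so that $d(p,m)\le c+2\kappa$. This proves \eqref{eq:claim}.

Take first $c=1$. If $\ell$ is the only member of $\Lambda$ meeting $H_1$, we are done. Otherwise let $\ell'$ be a second one. By \eqref{eq:claim}, Proposition \ref{prop:sparse} (iii) and \eqref{eq:near}, the mirrors $\ell$ and $\ell'$ meet in a point $x$ with $d(x,z)\le3\kappa+2$.

Now take $c=5\kappa+3$, with the corresponding point $p$ and coordinates. Then $2c+2\kappa<R$. By \eqref{eq:claim} and Proposition \ref{prop:sparse} (iii), every member of $\Lambda$ which meets $H_c$ passes through $x$. As $\Lambda$ is not a pencil, some member lies outside $H_c$.

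It remains to count the members meeting the hyperplane. We have
\begin{equation}\label{eq:far}
d(p,[x,z])\ge c-(3\kappa+2)=2\kappa+1 ,
\end{equation}
so $\angle_p(x,z)<\pi/4$ by \eqref{eq:angle}. Suppose that $m\in\Lambda$ contains a point $y$ with $\re y_1=0$. Then $y=p$ or $\angle_p(x,y)>\pi/4$. Since $[x,y]\subset m$, we get $d(p,m)\le\kappa$. If there were two such members, \eqref{eq:near} would give $d(p,x)\le2\kappa$, contradicting \eqref{eq:far}.
\end{proof}

\begin{prop}\label{prop:aspherical}
The surface $X_2$ is aspherical. For every Fermat curve $\Phi\subset X_2$ the homomorphism $\pi_1(\Phi)\to\pi_1(X_2)$ is injective.
\end{prop}

\begin{proof}
We show by induction on $|\Lambda|$ that for every finite $\Lambda\subset\Mh_2$ and every ball $B$,
\begin{equation}\tag{$*$}
W_\Lambda(B)\text{ is aspherical and its Fermat curves are $\pi_1$-injective.}
\end{equation}
For a pencil this is Lemma \ref{lemma:pencil}. Otherwise choose coordinates as in Lemma \ref{lemma:cut}. If $B$ misses the hyperplane, it misses a member of $\Lambda$ and we can use induction. If not, consider the non-empty Euclidean convex sets
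\[
B_+=B\cap\{\re z_1>-\varepsilon\},\qquad B_-=B\cap\{\re z_1<\varepsilon\},\qquad B_0=B_+\cap B_- .
\]
Let $\Lambda_+,\Lambda_-,\Lambda_0$ be the sets of members of $\Lambda$ which meet them. The closure of $B$ in $\BB$ is compact. So for small $\varepsilon>0$, both $\Lambda_+$ and $\Lambda_-$ are proper subsets of $\Lambda$, and $|\Lambda_0|\le1$. Since a line meets $B$ in a connected set, we have $\Lambda_+\cap\Lambda_-=\Lambda_0$.

Choose $x\in B_0$, lying on the member of $\Lambda_0$ if there is one. By Lemma \ref{lemma:pencil} (i), the spaces
\[
W_{\Lambda_+}(B_0)=W_{\Lambda_0}(B_0)\quad\text{and}\quad W_{\Lambda_+}(B_-)=W_{\Lambda_0}(B_-)
\]
both deformation retract onto the finite fibre over $x$. So the inclusion of the first into the second is a homotopy equivalence. By the gluing lemma for open coverings, so is the inclusion
\[
W_\Lambda(B_+)=W_{\Lambda_+}(B_+)\hookrightarrow W_{\Lambda_+}(B).
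\]
By induction, $W_\Lambda(B_+)$ is aspherical and its Fermat curves are $\pi_1$-injective. The same holds for $W_\Lambda(B_-)$.

These two open sets cover $W_\Lambda(B)$, and the components of their intersection are contractible. Hence $W_\Lambda(B)$ is homotopy equivalent to their disjoint union with finitely many $1$-cells attached. Such a space is aspherical. By the Seifert--van Kampen theorem, the fundamental group of each of its components is the free product of a free group and the fundamental groups of the components of $W_\Lambda(B_\pm)$ which it contains. Every Fermat curve lies in one of the two open sets, so $(*)$ follows.

A compact subset of $W_{\Mh_2}$ lies over some ball $B$, and $W_{\Mh_2}(B)=W_\Lambda(B)$ for the finite set $\Lambda$ of mirrors meeting $B$. Hence $W_{\Mh_2}$ is aspherical and its Fermat curves are $\pi_1$-injective. It is a covering space of $X_2$. A Fermat curve of $X_2$ maps to a point of $M_2'$, so it lifts isomorphically to a Fermat curve of $W_{\Mh_2}$. The proposition follows.
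\end{proof}

\section{The fundamental group of the conjugate surface is hyperbolic}\label{sec:4}

In this section we show that large balls in the universal covering of $X_2$ embed into one of finitely many hyperbolic spaces. This suffices because of the following theorem of Gromov \cite{Gromov}; see \cite[Theorem A.1]{Coulon} for a proof with these constants. Hyperbolicity with constant $\delta$ refers to the four point condition, which is inherited by subsets.

\begin{theo}[Gromov]\label{theo:CH}
Let $Y$ be a simply connected length space, let $\delta\ge0$ and let $\rho>10^7\delta$. If every ball of radius $\rho$ in $Y$ is $\delta$-hyperbolic, then $Y$ is hyperbolic.
\end{theo}

Fix once and for all a $\U(2)$-invariant Riemannian metric on the blow-up of $\BB$ at $0$ which dominates the pull-back of the complex hyperbolic metric and agrees with it outside $B(0,1)$. By Proposition \ref{prop:sparse} (iii), a ball of radius $R$ contains at most one \emph{multiple point}, that is, one point lying on several mirrors. So for any $\Lambda\subset\Mh_2$ we can insert this metric at all triple points of $\Lambda$. We measure the length of a path in $W_\Lambda$, or in a covering space of it, by projecting to the blow-up. Each component then becomes a proper geodesic space, and the projection to $\BB$ is $1$-Lipschitz. For $\Lambda=\Mh_2$ the length structure descends to $X_2$.

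By a \emph{model} we mean the universal covering of a component of $W_\Lambda$, where $\Lambda$ is a pencil of mirrors.

\begin{lemma}\label{lemma:model}
There is a $\delta$, independent of $R$ and $N$, such that all models are $\delta$-hyperbolic.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:sparse} (iv), the models belong to finitely many isometry classes independent of $R$ and $N$. So it suffices to show that each model $Z$ is hyperbolic. A geodesic space is hyperbolic if and only if it satisfies a linear isoperimetric inequality in the coarse sense \cite[III.H.2.7, III.H.2.9]{BH}. Thus we have to fill a loop of length $L$ by $O(L+1)$ cells of bounded diameter.

Let $x$ be a common point of the pencil, and for $y\in Z$ let $h(y)$ be the distance from $x$ to the image of $y$ in $\BB$. For $t\ge1$, the radial retraction of $\BB$ onto the closed ball of radius $t$ around $x$ lifts to a retraction
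\[
f_t\colon Z\longrightarrow Z_t=\{h\le t\}.
\]
It does not increase lengths. Since the curvature of $\BB$ is at most $-1$, it multiplies the lengths of paths in $\{h\ge t+1\}$ by at most $\sinh t/\sinh(t+1)\le e^{-1}$.

Consider a loop of length greater than $40$. Suppose that the maximum $r$ of $h$ on it is greater than $4$, and let it be attained at $y$. There are two cases.

Suppose that one of the two subarcs of length $20$ with end point $y$ stays in $\{h\ge r-2\}$. We replace it by its image under $f_{r-3}$, joined to its end points by two radial segments. The new arc has length at most $20/e+6<14$.

Otherwise there is a subarc through $y$ of length at most $40$ with both end points on $\{h=r-2\}$. Its part in $\{h\ge r-1\}$ has length at least $2$. Replacing the subarc by its image under $f_{r-2}$ shortens it by at least $2(1-e^{-1})>1$.

In both cases the loop is shortened by at least $1$ across a cell of perimeter at most $80$. After at most $L$ steps we reach a loop which has length at most $40$, or else has length at most $L$ and lies in $Z_4$. By Lemma \ref{lemma:pencil} (i), the deck group of $Z$ is trivial or the fundamental group of a closed surface of genus six. It acts properly and cocompactly on $Z_4$ with its length metric. So $Z_4$ is hyperbolic, and the remaining loop can be filled by $O(L+1)$ cells of bounded diameter.
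\end{proof}

Fix $\rho>10^7\delta$ with $\rho\geq 1$. Our last requirement on $R$ is $R>6\rho+\kappa+3$.

\begin{prop}\label{prop:hyperbolic}
The group $\pi_1(X_2)$ is word hyperbolic.
\end{prop}

\begin{proof}
Let $Y$ be the universal covering of $X_2$. It is also the universal covering of a component of $W_{\Mh_2}$. Let $y\in Y$ and let $q\in\BB$ be its image. We choose a ball $B\supset B(q,3\rho)$ as follows.

If there is a multiple point $x$ with $d(q,x)\le3\rho+\kappa+1$, put $B=B(x,6\rho+\kappa+2)$. By Proposition \ref{prop:sparse} (iii), the mirrors meeting $B$ are those through $x$, and no other multiple point has distance at most $1$ from $B$.

If there is no such point, put $B=B(q,3\rho)$. No multiple point has distance at most $1$ from $B$. By Proposition \ref{prop:sparse} (iii) and \eqref{eq:near}, at most one mirror meets $B$. Choose $x\in B$, lying on this mirror if there is one.

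In both cases the mirrors meeting $B$ form a pencil $\Lambda$ through $x\in B$, and
\[
W_{\Mh_2}(B)=W_\Lambda(B),
\]
with the same lengths of paths. Let $C$ be the component of this space containing the image of $y$. By Lemma \ref{lemma:pencil} (i), it retracts onto a point or a Fermat curve. By Proposition \ref{prop:aspherical}, the component of the preimage of $B$ in $Y$ which contains $y$ is therefore the universal covering $\tilde C$ of $C$. Again by Lemma \ref{lemma:pencil} (i), the inclusion of $C$ into its component of $W_\Lambda$ is a homotopy equivalence. So $\tilde C$ is also the preimage of $B$ in a model $Z$.

The projections to $\BB$ are $1$-Lipschitz. Hence in both $Y$ and $Z$ the ball of radius $3\rho$ around $y$ lies in $\tilde C$, and it contains all geodesics between points of the ball of radius $\rho$. So the balls of radius $\rho$ around $y$ in $Y$ and in $Z$ are isometric. By Lemma \ref{lemma:model} and Theorem \ref{theo:CH}, the space $Y$ is hyperbolic. The group $\pi_1(X_2)$ acts on it properly and cocompactly by isometries, and is therefore word hyperbolic.
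\end{proof}

We can now prove the main result.

\begin{theo}\label{theo:main}
There are a smooth connected complex projective surface $X$ and a smooth curve $\Phi\subset X$ of genus six with the following properties.
\begin{enumerate}[\upshape(i)]
\item The universal covering of $X$ is contractible.
\item The group $\pi_1(X)$ is torsion-free and word hyperbolic.
\item The homomorphism $\pi_1(\Phi)\to\pi_1(X)$ is injective.
\item Its image is contained in every subgroup of finite index of $\pi_1(X)$.
\end{enumerate}
In particular, $\pi_1(X)$ is a word hyperbolic K\"ahler group which is not residually finite.
\end{theo}

\begin{proof}
Take $X=X_2=X_1^\sigma$ and $\Phi=\Phi_1^\sigma$, with $\Phi_1$ as in Proposition \ref{prop:trivial}. Assertions (i) and (iii) are Proposition \ref{prop:aspherical}. The fundamental group of a closed aspherical manifold has no torsion, so (ii) follows from Proposition \ref{prop:hyperbolic}.

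By the Riemann existence theorem, a subgroup of finite index of $\pi_1(X)$ corresponds to a finite \'etale covering of $X$. Conjugating it by $\sigma^{-1}$ gives a finite \'etale covering of $X_1$. By Proposition \ref{prop:trivial}, the restriction of the latter to $\Phi_1$ is a disjoint union of copies of $\Phi_1$. Conjugating back, the original covering restricts to a disjoint union of copies of $\Phi$. This is (iv).
\end{proof}

Recall from \cite{Kollar} that a projective variety has \emph{large} fundamental group if the fundamental group of the normalization of every irreducible subvariety of positive dimension has infinite image. The same definition applies to the \'etale fundamental group.

\begin{cor}
Let $X$ and $\Phi$ be as in Theorem \ref{theo:main}. Every local system of finite-dimensional vector spaces on $X$, over any field, is constant on $\Phi$. In particular $\pi_1(X)$ is not linear. Moreover, the fundamental group of $X$ is large, but its \'etale fundamental group is not.
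\end{cor}

\begin{proof}
Finitely generated linear groups are residually finite by Malcev's theorem. So the first two assertions follow from (iii) and (iv). A subvariety whose normalization has finite image in $\pi_1(X)$ would give a compact analytic subset of positive dimension in the universal covering. Its homology class would pair non-trivially with a power of the K\"ahler class, contradicting (i). By (iv), the curve $\Phi$ has trivial image in the \'etale fundamental group.
\end{proof}

\begin{rem}
The metric used above is negatively curved only on a large scale, and we do not claim that $X$ carries a K\"ahler metric of negative sectional curvature. The triple points are essential for Proposition \ref{prop:trivial}. Our argument therefore does not decide whether the negatively curved coverings of \cite{ST}, which are branched along a smooth divisor, have residually finite fundamental groups.
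\end{rem}

\end{document}
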